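# Monochromatic distances in the plane: a linear bound for odd distances, and all large distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davies proved that every finite colouring of the plane has a monochromatic pair at an odd distance. We prove that every $k$-colouring has such a pair at an odd distance $O(k)$, which is optimal. The same holds for every nonzero residue class. We also prove that in every finite colouring one colour realises all sufficiently large real distances. This determines exactly which distance sets have finite chromatic number, and disproves a conjecture of Bukh. No measurability is assumed.

## 1. Introduction

For $D\subset(0,\infty)$, call a planar set *$D$-avoiding* if no two of its points are at a distance in $D$. Let $\chi(D)$ be the least number of $D$-avoiding sets that cover $\mathbb R^2$. Let $\bar\alpha(D)$ be the infimum, over finite nonempty $P\subset\mathbb R^2$, of the largest proportion of $P$ occupied by a $D$-avoiding subset. Then $\chi(D)\ge1/\bar\alpha(D)$. For integers $1\le p<q$ and $N\ge 1$, put
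$$D_{p,q,N}=\{p,\ p+q,\ \dots,\ p+(N-1)q\}.$$

### Previous results

Davies [6] solved Rosenfeld's odd distance problem by showing that $\chi(D_{p,q,N})\to\infty$ as $N\to\infty$. His graph that needs $k+1$ colours uses only distances larger than $q^{2k}$, so it cannot give a bound better than logarithmic in $N$. Davies, McCarty and Pilipczuk [8] extended the qualitative theorem to prime and polynomial distances.

For *measurable* colourings, all sufficiently large distances occur monochromatically. This is due to Furstenberg, Katznelson and Weiss [10], with other proofs in [2, 9].

In 2026, Davies [7] transferred measurable results to arbitrary colourings in dimensions at least four, for distances with rational squares. In the plane, OpenAI [13] proved a rigidity theorem for characters of the algebraic numbers, stated below. Li and Su [12] used it to show that $\bar\alpha(\{1\})$ is the supremum of the densities of measurable sets avoiding distance $1$. These planar arguments apply equally to any algebraic distances. I therefore regard it as known that every finite colouring realises all large *algebraic* distances.

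To my knowledge, two questions remained open.

* How fast does $\chi(D_{p,q,N})$ grow? I know of no determination of the order even for measurable colourings.
* What happens for transcendental distances? Bukh [4] conjectured that $\chi(D)$ is finite whenever $D$ is algebraically independent; see also [8, §5] and [7, §1].

### New results

Throughout, $c,C>0$ and the constants implied by $\lesssim$ are absolute.

**Theorem A.** For all integers $1\le p<q$ and $N\ge1$,
$$c\,q^{-6}N\ \le\ \frac1{\bar\alpha(D_{p,q,N})}\ \le\ \chi(D_{p,q,N})\ \le\ 4q^2N .$$
In particular $\chi(\{1,3,\dots,2N-1\})=\Theta(N)$. Every $k$-colouring of the plane has a monochromatic pair at an odd distance at most $Ck$, and this is optimal up to the value of $C$.

**Theorem B.** Every finite colouring of the plane has a colour class with the following two properties.

1. It realises all sufficiently large and all sufficiently small positive real distances.
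2. For every unbounded $D\subset(0,\infty)$, it contains a nondegenerate triangle with all three side lengths in $D$.

Consequently, for nonempty $D$, we have $\chi(D)<\infty$ if and only if $\inf D>0$ and $\sup D<\infty$.

Unbounded algebraically independent sets exist, so Bukh's conjecture is false. Part 2 gives three points of one colour at pairwise odd distances. No four points of the plane have pairwise odd distances [11].

The main new ingredients are the next two theorems.

**Theorem C.** Let $1\le p<q$ be integers. If a measurable subset of a disc of radius $R$ has no distance congruent to $p$ modulo $q$, then its area is at most $Cq^7R$.

The order $R$ is attained by open discs of diameter $1$ centred at points of $q\mathbb Z\times\{0\}$.

**Theorem D.** Every radial positive definite function $\varphi$ on $\mathbb R^2$ has the form $\varphi=\psi+a\mathbf 1_{\{0\}}$, where $a\ge0$ and $\psi$ is continuous, radial and positive definite.

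For measurable $\varphi$ this is a theorem of Crum [5]. Here no regularity is assumed.

### Results used

Besides textbook facts, we use two theorems. The first is decoupling for the cone, in its usual form with boundedly overlapping planks.

**Cone decoupling** (Bourgain–Demeter [3, Theorem 1.2]). Let $\omega_1,\dots,\omega_J$ be equally spaced points of the unit circle, and let
$$\Theta_j=\{(\xi,\tau)\in\mathbb R^2\times[\tfrac14,4]:\ \big||\xi|-\tau\big|\le10J^{-2},\ \ |\xi-\tau\omega_j|\le10J^{-1}\}.$$
If $F_j\in L^2\cap L^6(\mathbb R^3)$ has Fourier support in $\Theta_j$, then for every $\varepsilon>0$,
$$\Big\|\sum_jF_j\Big\|_6\le C_\varepsilon J^\varepsilon\Big(\sum_j\|F_j\|_6^2\Big)^{1/2}.$$
By rescaling, the same holds for the sets $K\Theta_j$, for any $K>0$.

For the second, identify $\mathbb R^2$ with $\mathbb C$ and regard $\overline{\mathbb Q}\subset\mathbb C$ as a discrete additive group. Let $\mathcal C$ be the $\sigma$-compact subgroup of its dual consisting of the characters $z\mapsto e^{i\xi\cdot z}$ with $\xi\in\mathbb R^2$.

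**Haar rigidity** (OpenAI [13, Theorem 2.3], as quoted in [12, Theorem 5.1]). Let $\nu$ be a Borel probability measure on the dual of $\overline{\mathbb Q}$ that is invariant under multiplication by every algebraic number of modulus $1$. If $\nu(\mathcal C)=0$, then $\nu$ is Haar measure.

Reference [13] is a preprint, and [12] reports that this theorem has a machine-checked Lean proof. Theorem C uses only decoupling. Theorems B and D use only Haar rigidity. Theorem A uses both.

## 2. An inequality for periodic functions on lines

Write $e(y)=e^{2\pi iy}$, $\mathbb T=\mathbb R/\mathbb Z$ and $Y=S^1\times\mathbb R\times\mathbb T$. Both $S^1$ and $\mathbb T$ carry their Haar probability measures. Let $\omega^\perp$ be $\omega$ rotated by a right angle. For a bounded Borel function $h$ on $Y$, define
$$Xh(x)=\int_{S^1}h(\omega,\ x\cdot\omega^\perp,\ x\cdot\omega)\,d\omega\qquad(x\in\mathbb R^2).$$
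Thus $h$ places a $1$-periodic function on each line $\{s\omega^\perp+t\omega:t\in\mathbb R\}$, and $Xh(x)$ averages these functions over the lines through $x$.

**Proposition 1.** Let $h:Y\to[-1,1]$ be Borel and compactly supported. Suppose that $\int_{\mathbb T}h(\omega,s,t)\,dt=0$ for all $(\omega,s)$. Then
$$\|Xh\|_{L^6(\mathbb R^2)}^6\lesssim\|h\|_{L^2(Y)}^2 .$$

We begin with an $L^2$ estimate.

**Lemma 2.** Let $0<a\le1$, and let
$$g(\omega,s,t)=\sum_{m\in\mathbb Z}\int_{\mathbb R}G_m(\omega,\eta)\,e(\eta s+mt)\,d\eta$$
be a finite sum, where each $G_m\in L^1\cap L^2(S^1\times\mathbb R)$ vanishes for $|\eta|<a$. Then $\|Xg\|_2^2\le2a^{-1}\|g\|_2^2$.

*Proof.* For a Schwartz function $f$ on $\mathbb R^2$,
$$\langle Xg,f\rangle=\sum_m\iint G_m(\omega,\eta)\,\overline{\hat f(m\omega+\eta\omega^\perp)}\,d\eta\,d\omega .$$
Put $\sigma(r)=\int_{S^1}|\hat f(r\omega)|^2d\omega$. For fixed $m$ and $\eta$, the point $m\omega+\eta\omega^\perp$ is uniformly distributed on the circle of radius $r=\sqrt{m^2+\eta^2}$. By Cauchy–Schwarz and Plancherel,
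$$|\langle Xg,f\rangle|^2\le\|g\|_2^2\sum_{m\in\mathbb Z}\int_{|\eta|\ge a}\sigma\big(\sqrt{m^2+\eta^2}\big)\,d\eta=2\|g\|_2^2\int_0^\infty\sigma(r)w(r)\,r\,dr,$$
where
$$w(r)=\sum_{m:\ r^2-m^2\ge a^2}(r^2-m^2)^{-1/2}.$$
The terms with $0\le m\le r-1$ sum to at most $\int_0^r(r^2-y^2)^{-1/2}dy=\pi/2$. There is at most one further term with $m\ge0$, and it is at most $1/a$. Hence $w(r)\le\pi+2/a\le2\pi/a$. Since $\|f\|_2^2=2\pi\int_0^\infty\sigma(r)\,r\,dr$, the lemma follows by duality. ∎

Lemma 2 loses a factor at low frequencies $\eta$. We recover it by adding a time variable and decoupling, a strategy that goes back to Wolff's work on local smoothing [14].

*Proof of Proposition 1.*

**Step 1: smoothing.** Convolve $h$ on the group $Y$ with a nonnegative approximate identity that is smooth and compactly supported in $(\omega,s)$ and is a Fejér kernel in $t$. This preserves the hypotheses and does not increase the $L^2$ norm. The resulting functions $h_n$ converge to $h$ in $L^1(Y)$. For every positive integer $M$, Fubini's theorem gives
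$$\int_{|x|\le M}|X(h_n-h)|\,dx\le2M\|h_n-h\|_1.$$
So a subsequence of $Xh_n$ converges to $Xh$ almost everywhere. By Fatou's lemma, we may assume that $h$ is smooth and is a trigonometric polynomial in $t$ with no constant term.

**Step 2: decomposition.** Fix a smooth even function $b:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\beta(y)=b(y)-b(2y)$ and $\beta_+=\beta\mathbf 1_{(0,\infty)}$. Both are smooth and are supported where $\frac12\le|y|\le2$.

Let $(\eta,m)$ be the frequencies dual to $(s,t)$, and let $K,L,M$ range over $\{1,2,4,\dots\}$. Define $h^\sharp$, $h^\pm_{K,L}$ and $h^\flat_M$ by applying to $h$ the respective Fourier multipliers
$$1-b(\eta),\qquad\beta(L\eta)\,\beta_+(\pm m/K),\qquad b(2M\eta).$$
Since the frequency $m=0$ is absent, telescoping gives
$$h=h^\sharp+\sum_{L\le M}\sum_K\big(h^+_{K,L}+h^-_{K,L}\big)+h^\flat_M,$$
and the sum over $K$ is finite.

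Each multiplier is convolution with a measure of total variation $\lesssim1$. In the variable $t$, this holds because the kernel is the periodisation of $K\check\beta_+(\pm Kt)$. Hence every piece $g$ satisfies
$$\|g\|_\infty\lesssim1,\qquad\|g\|_2\le\|h\|_2. \tag{1}$$

Since $h$ is bounded and compactly supported, $\|h^\flat_M\|_\infty\to0$ as $M\to\infty$. By (1) and Lemma 2 with $a=1$,
$$\|Xh^\sharp\|_6^6\le\|Xh^\sharp\|_\infty^4\|Xh^\sharp\|_2^2\lesssim\|h\|_2^2.$$
Also $h^-_{K,L}$ is the complex conjugate of $h^+_{K,L}$, and $\sum_{K,L}(KL)^{-1/12}<\infty$. By the triangle inequality and Fatou's lemma, it remains to prove
$$\|Xh^+_{K,L}\|_6^6\lesssim(KL)^{-1/2}\|h\|_2^2. \tag{2}$$

**Step 3: angular pieces.** Put $g=h^+_{K,L}$ and $J=KL$. Divide $S^1$ into $J$ equal arcs $I_j$ with midpoints $\omega_j$. On $\mathbb R^2\times\mathbb T$ define
$$u_j(x,t)=\int_{I_j}g(\omega,\ x\cdot\omega^\perp,\ x\cdot\omega+t)\,d\omega,\qquad u=\sum_ju_j .$$
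Then $Xg=u(\cdot,0)$, and $\|u_j\|_\infty\lesssim J^{-1}$ by (1).

For fixed $t$, apply Lemma 2 with $a=1/(2L)$ to each function $\mathbf 1_{I_j}(\omega)\,g(\omega,s,\cdot+t)$. Summing over $j$ gives $\sum_j\|u_j(\cdot,t)\|_2^2\le4L\|h\|_2^2$. Therefore
$$\sum_j\|u_j\|_{L^6(\mathbb R^2\times\mathbb T)}^6\lesssim J^{-4}L\,\|h\|_2^2. \tag{3}$$

**Step 4: decoupling.** As a function on $\mathbb R^3$, $u_j$ has Fourier support in the set of points
$$(\xi,\tau)=(m\omega+\eta\omega^\perp,\ m),\qquad\omega\in\overline{I_j},\quad K/2\le m\le2K,\quad|\eta|\le2/L.$$
At these points,
$$0\le|\xi|-\tau\le\frac{\eta^2}{2m}\le\frac{4K}{J^2},\qquad|\xi-\tau\omega_j|\le\frac{2\pi K}J+\frac2L<\frac{9K}J .$$

Fix a nonzero Schwartz function $\rho$ on $\mathbb R$ with compactly supported Fourier transform. For all small $\delta>0$, the function $F_j(x,t)=u_j(x,t)\rho(\delta t)$ lies in $L^2\cap L^6(\mathbb R^3)$ and has Fourier support in $K\Theta_j$. By periodicity,
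$$\delta\|F_j\|_6^6\longrightarrow\|\rho\|_6^6\,\|u_j\|^6_{L^6(\mathbb R^2\times\mathbb T)}\qquad(\delta\to0),$$
and likewise for $\sum_j F_j$ and $u$.

Apply cone decoupling with $\varepsilon=1/12$ and let $\delta\to0$. Using Hölder's inequality and (3), with the norms of $u$ and $u_j$ taken on $\mathbb R^2\times\mathbb T$, we get
$$\|u\|_6^6\lesssim J^{1/2}\Big(\sum_j\|u_j\|_6^2\Big)^3\le J^{5/2}\sum_j\|u_j\|_6^6\lesssim J^{-3/2}L\,\|h\|_2^2. \tag{4}$$

**Step 5: restriction to $t=0$.** For fixed $x$, the function $u(x,\cdot)^3$ is a trigonometric polynomial with frequencies in $[1,6K]$. Cauchy–Schwarz and Parseval give
$$|u(x,0)|^6\le6K\int_{\mathbb T}|u(x,t)|^6\,dt .$$
Integrating in $x$ and using (4) gives $\|Xg\|_6^6\lesssim KL\,J^{-3/2}\|h\|_2^2$. This is (2). ∎

## 3. Proof of Theorem C

Put $\theta=p/q\in(0,1)$. After scaling by $1/q$, it suffices to prove the following: if a measurable set $A\subset\{|x|\le R\}$ has no distance in $\theta+\mathbb Z$, then $|A|\lesssim q^6R$. By inner regularity we may assume that $A$ is compact.

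Record the trace of $A$ on each line modulo one:
$$G_{\omega,s}=\{t\bmod1:\ s\omega^\perp+t\omega\in A\}\subset\mathbb T .$$
These are the sections of a compact subset of $Y$.

We claim that $|G_{\omega,s}|\le1-1/q$. Otherwise the $q$ sets $G_{\omega,s}-j\theta$, for $0\le j<q$, have a common point $y$. Choose real numbers $t_j\equiv y+j\theta\pmod1$ with $s\omega^\perp+t_j\omega\in A$, and put $t_q=t_0$. Since $q\theta\in\mathbb Z$, all $q$ differences $t_{j+1}-t_j$ lie in $\theta+\mathbb Z$. They are nonzero and sum to zero, so one is positive. That difference is a forbidden distance in $A$. This proves the claim.

Now let
$$h(\omega,s,t)=\mathbf 1_{G_{\omega,s}}(t)-|G_{\omega,s}| .$$
This function satisfies the hypotheses of Proposition 1. It vanishes for $|s|>R$, so $\|h\|_2^2\le2R$.

If $x\in A$, then $x\cdot\omega\bmod1$ lies in $G_{\omega,\,x\cdot\omega^\perp}$ for every $\omega$. By the claim, $Xh(x)\ge1/q$. Hence
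$$q^{-6}|A|\le\|Xh\|_6^6\lesssim R .\qquad∎$$

## 4. Proof of Theorem D

Let $F\subset\mathbb C$ be a countable algebraically closed field that is closed under complex conjugation. Every complex number lies in such a field. Put $F_{\mathbb R}=F\cap\mathbb R$ and $U=\{u\in F:|u|=1\}$. Then $F=F_{\mathbb R}+iF_{\mathbb R}$.

The next lemma lets us pass from algebraic to arbitrary distances. A *random subspace* $W$ is one for which every event $\{v\in W\}$ is measurable. The proof uses points on a circle with polynomially related distances, in the spirit of Anning and Erdős [1].

**Lemma 3.** Let $W$ be a random $\overline{\mathbb Q}$-linear subspace of $F$ whose law is invariant under multiplication by $U$. If $W\ne F$ almost surely, then $W=\{0\}$ almost surely.

*Proof.* Put $\pi(v)=\mathbb P(v\in W)$. Then $\pi(uv)=\pi(2v)=\pi(v)$ for all $u\in U$. Suppose the conclusion fails. Since $F$ is countable, $\pi(v_0)>0$ for some $v_0\ne0$. Replacing $W$ by $v_0^{-1}W$, we may assume that $\pi(1)>0$. Fix $n$ with $n\pi(1)\ge2$.

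Let $y\in F_{\mathbb R}\cap[-1,1]$ and put $u=y+i\sqrt{1-y^2}\in U$. The $n$ events $\{u^{2j}\in W\}$, for $1\le j\le n$, each have probability $\pi(1)$. By Bonferroni's inequality, the probabilities of their pairwise intersections sum to at least $n\pi(1)-1\ge1$.

For $j<l$ we have
$$u^{2j}+u^{2l}=2u^{j+l}\,T_{l-j}(y),$$
where $T_m$ is the Chebyshev polynomial of degree $m$. It has integer coefficients and leading coefficient $2^{m-1}$. Since $W$ is closed under addition,
$$\sum_{1\le j<l\le n}\pi\big(T_{l-j}(y)\big)\ge1\qquad\text{for every }y\in F_{\mathbb R}\cap[-1,1]. \tag{5}$$

We contradict (5) by choosing $y$ at random. Enumerate $F_{\mathbb R}$ as $e_1=1,e_2,e_3,\dots$. Given positive integers $d$ and $M$, put
$$y=x_1e_1+\dots+x_de_d,$$
where the $x_r$ are independent of each other and of $W$, and are uniform on a set of $M$ rationals. Choose these rationals so small that $|y|\le1$ always holds.

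Fix a value of $W$ that omits some $e_r$ with $r\le d$. Choose a $\mathbb Q$-linear map $\lambda:F\to\mathbb Q$ that vanishes on $W$ and has $\lambda(e_r)\ne0$. For $m\ge1$, the expression $\lambda(T_m(y))$ is a rational polynomial in $x_1,\dots,x_d$ of degree at most $m$. Its coefficient of $x_1^{m-1}x_r$ is $m2^{m-1}\lambda(e_r)$ if $r>1$, and $2^{m-1}\lambda(e_1)$ if $r=1$. So the polynomial is nonzero. By the Schwartz–Zippel lemma, $T_m(y)\in W$ with probability at most $m/M$.

Averaging (5) over $y$ therefore gives
$$1\le\binom n2\Big(\mathbb P(e_1,\dots,e_d\in W)+\frac nM\Big).$$
As $d\to\infty$, the probability on the right tends to $\mathbb P(F_{\mathbb R}\subset W)$. This is $0$, because $F_{\mathbb R}\subset W$ implies $F=F_{\mathbb R}+iF_{\mathbb R}\subset W$. Taking $d$ and $M$ large gives a contradiction. ∎

*Proof of Theorem D.* By Bochner's theorem for the discrete group $F$, there is a unique finite positive measure $\mu$ on the compact dual $\widehat F$ such that
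$$\varphi(v)=\int\gamma(v)\,d\mu(\gamma)\qquad(v\in F).$$
Since $\varphi$ is radial, $\mu$ is invariant under $\gamma\mapsto\gamma(u\,\cdot)$ for every $u\in U$.

For $v\in F$, let $\gamma_v$ be the character $z\mapsto\gamma(zv)$ of $\overline{\mathbb Q}$. Define
$$W(\gamma)=\{v\in F:\ \gamma_v\in\mathcal C\}.$$
This is a $\overline{\mathbb Q}$-subspace, because $\mathcal C$ is a group and is preserved by the substitutions $z\mapsto az$ with $a\in\overline{\mathbb Q}$. Each set $\{\gamma:v\in W(\gamma)\}$ is Borel, and $W(\gamma(u\,\cdot))=u^{-1}W(\gamma)$.

If the invariant set $\{W\ne F\}$ has positive measure, apply Lemma 3 to the normalised restriction of $\mu$ to it. In either case, $\mu$ is carried by the two invariant Borel sets
$$Z_0=\{\gamma:W(\gamma)=\{0\}\},\qquad Z_1=\{\gamma:W(\gamma)=F\}.$$

*The part on $Z_0$.* Let $v\ne0$. The image of $\mu|_{Z_0}$ under $\gamma\mapsto\gamma_v$ is invariant under algebraic rotations and gives no mass to $\mathcal C$. By Haar rigidity it is a multiple of Haar measure. Its Fourier coefficient at $z=1$ therefore vanishes, that is, $\int_{Z_0}\gamma(v)\,d\mu=0$.

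*The part on $Z_1$.* Put
$$\psi_F(v)=\int_{Z_1}\gamma(v)\,d\mu,\qquad\Delta(v)=\Big(\int_{Z_1}|\gamma(v)-1|^2d\mu\Big)^{1/2}.$$
The function $\Delta$ is subadditive and $U$-invariant. On $Z_1$ we have $\gamma_1\in\mathcal C$, so $\Delta(1/n)\to0$ by dominated convergence.

If $v\in F$ and $0<|v|\le2/n$, then $v=(u_++u_-)/n$, where
$$u_\pm=\frac v{|v|}\Big(y\pm i\sqrt{1-y^2}\Big)\in U,\qquad y=\frac{n|v|}2 .$$
Thus $\Delta(v)\le2\Delta(1/n)$. Since $|\psi_F(w+v)-\psi_F(w)|\le\mu(Z_1)^{1/2}\Delta(v)$, the function $\psi_F$ is uniformly continuous on $F$. It extends to a continuous positive definite function on $\mathbb C$.

We have shown that $\varphi=\psi_F+\mu(Z_0)\mathbf 1_{\{0\}}$ on $F$. As $F$ varies, the continuous functions $\psi_F$ all agree on the dense set $\overline{\mathbb Q}\setminus\{0\}$, so they are a single function $\psi$. Hence $\varphi=\psi$ on $\mathbb C\setminus\{0\}$ and $\varphi(0)\ge\psi(0)$. In particular $\psi$ is radial. ∎

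## 5. Proof of Theorem B

Let $\Gamma$ be the group of orientation-preserving isometries of the plane. Given a $k$-colouring, let $\Omega$ be the closure of its $\Gamma$-orbit in the compact space $\{1,\dots,k\}^{\mathbb R^2}$.

By the Markov–Kakutani theorem, $\Omega$ carries translation-invariant Radon probability measures. Rotations about $0$ commute with each other and preserve the compact convex set of these measures. A second application of the theorem gives a $\Gamma$-invariant measure.

Let $\mu$ be an extreme point of the set of $\Gamma$-invariant Radon probability measures. Every $\Gamma$-invariant function in $L^2(\mu)$ is constant, since otherwise conditioning on a level set would decompose $\mu$.

Choose a colour that appears at $0$ with probability $\delta\ge1/k$. Let $f_z$ be the indicator of the event that $z$ has this colour. If $\mathbb E[f_{z_1}\cdots f_{z_m}]>0$, then the corresponding open subset of $\Omega$ meets the orbit. So the original colour class contains a congruent copy of $\{z_1,\dots,z_m\}$.

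**Part 1.** The covariance $\langle f_z-\delta,f_w-\delta\rangle$ is a radial positive definite function of $z-w$. By Theorem D, Bochner's theorem and averaging over rotations, there is a finite positive measure $\nu$ on $\mathbb R^2$ such that
$$\mathbb E[f_0f_z]=\delta^2+\int J_0(|z||\xi|)\,d\nu(\xi)\qquad(z\ne0).$$
Here $J_0$ is the Bessel function, which is continuous, equals $1$ at $0$, and tends to $0$ at infinity. The integral tends to $\nu(\mathbb R^2)\ge0$ as $z\to0$, and to $\ell:=\nu(\{0\})\ge0$ as $|z|\to\infty$. This proves part 1.

**Part 2.** Let $H$ be the closed span of the vectors $f_w-\delta$. For each fixed $w$, we have $\langle f_z-\delta,f_w-\delta\rangle\to\ell$ as $|z|\to\infty$. The bounded family $f_z-\delta$ therefore converges weakly to the unique $g\in H$ satisfying $\langle g,f_w-\delta\rangle=\ell$ for all $w$. By uniqueness $g$ is $\Gamma$-invariant, hence constant. It has mean zero, so $g=0$.

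By part 1, choose $r\in D$ with $\mathbb E[f_0f_r]>0$. For $R\in D$ with $R>r$, let $z_R$ be a point at distance $R$ from both $0$ and $r$. As $R\to\infty$ in $D$,
$$\mathbb E[f_0f_rf_{z_R}]\longrightarrow\delta\,\mathbb E[f_0f_r]>0 .$$
So the colour class contains a triangle with sides $r,R,R$. This proves part 2.

**The criterion for finiteness.** Part 1 shows that $\chi(D)=\infty$ if $\inf D=0$ or $\sup D=\infty$. Otherwise, tile the plane by squares of diameter less than $\inf D$. Colour each square by its two indices modulo a sufficiently large integer. Every colour class is then $D$-avoiding. ∎

## 6. Proof of Theorem A

We first pass from finite sets to measurable sets. The argument follows OpenAI [13] and Li and Su [12], who treat $D=\{1\}$. Theorem D makes it valid for arbitrary real distances.

**Proposition 4.** Let $D\subset(0,\infty)$ be finite and let $Q$ be a disc. There is a measurable $D$-avoiding set $A\subset Q$ with $|A|\ge\bar\alpha(D)|Q|$.

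*Proof.* Put $\alpha=\bar\alpha(D)$. Let $\Omega\subset\{0,1\}^{\mathbb R^2}$ be the compact space of all $D$-avoiding sets $S$.

*An invariant random set.* Take a Følner net $(P_i)$ of finite subsets of the discrete abelian group $\mathbb R^2$. Choose $D$-avoiding sets $S_i\subset P_i$ with $\#S_i\ge\alpha\,\#P_i$. Consider the law of $S_i-z$, with $z$ uniform in $P_i$. Any weak-* cluster point of these laws is translation invariant and gives the clopen event $\{0\in S\}$ probability at least $\alpha$.

The Radon probability measures with these two properties form a compact convex set that is preserved by rotations about $0$. By Markov–Kakutani, one of them is also rotation invariant. Call it $\mu$.

Put $f_z=\mathbf 1_{\{z\in S\}}$. By Theorem D,
$$\mathbb E[f_zf_w]=\psi(z-w)+a\mathbf 1_{\{z=w\}},$$
where $\psi$ is continuous. Since $S$ is $D$-avoiding, $\psi(z)=0$ whenever $|z|\in D$.

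*Removing the discontinuous part.* Let $g_{z,n}=\frac1n\sum_{j=1}^nf_{z+j/n^2}$. Then
$$\langle g_{z,n},g_{w,m}\rangle\longrightarrow\psi(z-w)\qquad(n,m\to\infty),$$
because $\psi$ is continuous and coincident points contribute at most $a/\max(n,m)$. Taking $w=z$ shows that $g_{z,n}$ converges in $L^2(\mu)$. Its limit $g_z$ satisfies
$$0\le g_z\le1,\qquad\mathbb E g_z\ge\alpha,\qquad\mathbb E[g_zg_w]=\psi(z-w).$$

In particular $z\mapsto g_z$ is uniformly continuous into $L^2(\mu)$. Let $[z]_n$ denote $z$ rounded to a grid so fine that $\|g_{[z]_n}-g_z\|_2\le2^{-n}$ for all $z$. Using $[0,1]$-valued representatives, set
$$G(z,S)=\limsup_{n\to\infty} g_{[z]_n}(S).$$
This function is jointly measurable, and for each $z$ it equals $g_z$ almost surely.

*Choosing a sample.* By Tonelli's theorem, there is an $S$ such that $\int_QG(z,S)\,dz\ge\alpha|Q|$ and
$$\int_{\mathbb R^2}\int_{S^1}G(z,S)\,G(z+r\omega,S)\,d\omega\,dz=0\qquad\text{for every }r\in D. \tag{6}$$
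Let $A_0=\{z\in Q:G(z,S)>0\}$. Let $A$ be the set of points of $A_0$ at which $A_0$ has Lebesgue density $1$. Then $|A|=|A_0|\ge\alpha|Q|$.

Suppose that $x,y\in A$ and $|x-y|=r\in D$. For small $\varepsilon>0$,
$$|B(x,\varepsilon)\setminus A_0|+|B(y,2\varepsilon)\setminus A_0|<\pi\varepsilon^2 .$$
So for every $\omega$ in the arc $|x+r\omega-y|<\varepsilon$, the set of $z\in B(x,\varepsilon)$ with $z\in A_0$ and $z+r\omega\in A_0$ has positive measure. This contradicts (6). Hence $A$ is $D$-avoiding. ∎

**The lower bound.** Apply Proposition 4 to $D=D_{p,q,N}$ and a disc $Q$ of radius $qN/2$. Every distance in $Q$ that is congruent to $p$ modulo $q$ belongs to $D$. So Theorem C applies to the resulting set $A$, and
$$\bar\alpha(D)\,\frac{\pi q^2N^2}4\le|A|\lesssim q^8N .$$
Thus $\bar\alpha(D)\lesssim q^6/N$.

**The upper bound.** Give the square $[\frac i2,\frac{i+1}2)\times[\frac j2,\frac{j+1}2)$ the colour
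$$(i\bmod2q,\ \ j\bmod2qN).$$
This uses $4q^2N$ colours. Two points of the same colour in different rows are more than $qN-\frac12$ apart, which exceeds $\max D$.

Two points of the same colour in the same row differ by $(qm,0)+v$, with $m\in\mathbb Z$ and $|v|<1$. Their distance differs from $q|m|$ by less than $1$, so it is not congruent to $p$ modulo $q$. Hence $\chi(D)\le4q^2N$. ∎
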